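# Absolutely continuous spectrum for slowly decaying random potentials, and quantum diffusion in the Anderson model up to stretched-exponential times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Gaussian random Schrödinger operators on $\mathbb Z^d$, $d\ge2$. If the potential decays like $|x|^{-\sigma}$ with $0<\sigma\le\frac12$, then at every coupling the spectrum in $[-2d,2d]$ is almost surely purely absolutely continuous. For the non-decaying Anderson model at small coupling $\lambda$, we prove a local law and quantum diffusion up to times $\exp(\lambda^{-c})$, and a stretched-exponential lower bound on the localization length. Both results come from one supermartingale, built from the electrical network defined by the squared entries of the resolvent.

## 1. Results

Let $d\ge2$ and $H=\Delta+V$ on $\ell^2(\mathbb Z^d)$. Here $\Delta f(x)=\sum_{|y-x|=1}f(y)$, and the $V_x$ are independent centered Gaussians with variances $s_x$.

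### Previous work

*Decaying potentials, $s_x\sim\lambda^2|x|^{-2\sigma}$.* Bourgain [B1] proved absolutely continuous (a.c.) spectrum on $\mathbb Z^2$ for $\sigma>\frac12$. For $d\ge5$ and $\sigma>\frac13$ he constructed an extended state for a renormalized operator [B2]. On $\mathbb Z^2$, Chen [C] bounded the localization length below by $2^{\lambda^{-1/4+o(1)}}$ for $\sigma=\frac12$ and by $\lambda^{-(2-o(1))/(1-2\sigma)}$ for $\sigma<\frac12$. He recorded the suspicion that there is substantial point spectrum for $\sigma<\frac12$, as there is in one dimension [DSS]. To my knowledge the spectral type for $\sigma\le\frac12$ has remained open.

*The Anderson model, $s_x=\lambda^2$.* Schlag, Shubin and Wolff [SSW] obtained localization length at least $\lambda^{-2+o(1)}$ for $d=2$. Erdős, Salmhofer and Yau [ESY] proved diffusion slightly beyond time $\lambda^{-2}$ for $d\ge3$. The best bounds are those of Black, Drogin and Hernández [BDH]: diffusion up to time $\lambda^{-2-\kappa_d+o(1)}$ and localization length at least $\lambda^{-2-\kappa_d/2+o(1)}$, with $\kappa_2=\frac2{13}$ and $\kappa_3=\frac29$. Superpolynomial and stretched-exponential bounds are known for two-dimensional random band matrices [DYYY, LY], where the number of random entries per row tends to infinity.

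Two 2026 preprints of OpenAI claim, for Anderson models, pure point spectrum when $d=2$ and an interval of a.c. spectrum when $d\ge3$. I know them only through [LY, JL2] and do not use them. According to [LY], they leave the quantitative questions open.

### New results

**Theorem 1.** Let $d\ge2$ and $0<\sigma\le\frac12$. Suppose that for some $C_0$,
$$C_0^{-1}\langle x\rangle^{-2\sigma}\le s_x\le C_0\langle x\rangle^{-2\sigma},\qquad |s_x-s_y|\le C_0\langle x\rangle^{-2\sigma-1}\quad\text{for }|x-y|=1 .$$
Then almost surely the spectrum of $H$ in $[-2d,2d]$ is purely absolutely continuous and fills this interval.

This covers $s_x=\lambda^2\langle x\rangle^{-2\sigma}$ for every $\lambda>0$.

Let $\mathsf e(p)=2\sum_j\cos p_j$ be the symbol of $\Delta$, and let $\Sigma=\{-2d,-2d+4,\dots,2d\}$ be its critical values. A compact interval $I\subset(-2d,2d)\setminus(\Sigma\cup\{0\})$ is called *regular*. Put $m_0(z)=(\Delta-z)^{-1}_{00}$. For $E\in I$ put $m_0(E)=m_0(E+i0)$ and $\rho(E)=\operatorname{Im}m_0(E)>0$. Let $\upsilon(E)^2$ be the mean of $|\nabla\mathsf e|^2$ under the normalized measure $\delta(\mathsf e(p)-E)\,dp$.

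**Theorem 2.** Let $d\ge2$, $s_x=\lambda^2$, and let $I$ be regular. There are $c,C,\lambda_0>0$ such that the following hold for $0<\lambda<\lambda_0$, with $\eta_*=\exp(-\lambda^{-c})$.

**(a) Local law.** For each $x$, with probability at least $1-\eta_*^{10}$,
$$|(H-E-i\eta)^{-1}_{xx}-m_0(E)|\le\lambda^c\qquad\text{for all }E\in I,\ \eta_*\le\eta\le\lambda^2 .$$

**(b) Localization length.** Let $(E_j,\psi_j)$ be orthonormal eigenpairs of the restriction of $H$ to $[-\ell,\ell]^d$. Then
$$\limsup_{\ell\to\infty}\ (2\ell+1)^{-d}\,\mathbb E\,\#\{j:E_j\in I,\ \|\psi_j\|_\infty^2>C\eta_*\}\le\eta_* .$$
All other eigenfunctions with energy in $I$ have mass $O(\eta_*^{1/2})$ in every ball of radius $\exp(\lambda^{-c}/2d)$.

**(c) Diffusion.** Fix $E\in I$ and $\xi\in\mathbb R^d$. As $\lambda\to0$ and $\eta/\lambda^2\to0$, subject to $\eta\ge\eta_*$,
$$\eta\sum_ye^{i\lambda\sqrt\eta\,\xi\cdot y}\,\mathbb E|(H-E-i\eta)^{-1}_{0y}|^2\longrightarrow\frac{\rho(E)}{1+\mathsf D(E)|\xi|^2},\qquad \mathsf D=\frac{\upsilon^2}{4d\rho}.$$

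Part (c) is diffusion in the energy-resolved, time-averaged sense at time scale $1/\eta$. Its right side is the Fourier–Laplace transform of a heat kernel. The exponent $c$ obtained here is small; for $d=2$ the conjectured localization length is $\exp(\mathrm{const}\cdot\lambda^{-2})$.

### Method

We reveal the potential by Brownian motions and replace the unrevealed part by a complex absorbing potential. This is the method of characteristics from random matrix theory [vSW, YY]. The role of the $\ell^4$ norm of the resolvent comes from [BDH]. For band matrices, [LY] closes such a flow at the level of two resolvents by a different argument.

We regard the absorbing sites as terminals of an electrical network, like Büttiker's probes [Bü]. The main observation is that the errors in the flow are small relative to the Dirichlet form of this network (Lemma 4). A local effective resistance is therefore almost a supermartingale (Lemma 5). A feedback term stabilizes the diagonal of the resolvent, and sites that misbehave are frozen and treated last. Sections 2 and 3 use no geometry. The lattice enters only through deterministic estimates at time zero.

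## 2. The flow

In Sections 2 and 3 we fix the following data:

- $A_0=H_0-i\eta^0$, where $H_0$ is a bounded real symmetric operator on $\ell^2(\mathbb Z^d)$ and $\eta^0$ is a bounded function with positive infimum;
- a finite set $X$, variances $s_x>0$ for $x\in X$, and $m_*\in\mathbb C$ with $\operatorname{Im}m_*=1$;
- a multiple $q$ of $4$, larger than an absolute constant, and $\epsilon=q^{-20}$.

In this section all constants $C$ are absolute.

### 2.1 States

A *state* consists of $V\in\mathbb R^X$, remaining variances $\mu\in(0,\infty)^X$, a vector $m\in\mathbb C^X$ with $\operatorname{Im}m>0$, and a set $D\subset X$ of *active* sites. Put
$$G=(A_0+V-\mu m)^{-1},\quad F_{xy}=|G_{xy}|^2,\quad a_x=\operatorname{Im}G_{xx},\quad \kappa_x=\mu_x\operatorname{Im}m_x,\quad u_x=G_{xx}-m_x .$$
The matrix $G$ is symmetric. In Sections 2 and 3, the symbols $\int$, $\|\cdot\|_p$ and $\langle\cdot,\cdot\rangle$ refer to the measure $\kappa$ on $D$. For any site $x$, let $G_x,F_x$ be the rows restricted to $D$, and set
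$$Pf(x)=\int F_xf,\qquad Sf(x)=\int G_x^2f,\qquad Q(x)=\|F_x\|_2^2 .$$

Let $\mathcal C$ be the disjoint union of $D$ and a copy of $\mathbb Z^d$. Give it the measure $\hat\kappa$ equal to $\kappa$ on $D$ and to $\eta^0+\kappa1_{X\setminus D}$ on the copy. Write $\|\cdot\|_{\mathcal C}$ for its $L^2$ norm. Lift $G$ to $\mathcal C\times\mathcal C$, and extend functions on $D$ by zero. The resolvent identity gives the Ward identity
$$\sum_{y\in\mathcal C}\hat\kappa_yG_{xy}\bar G_{yx'}=\operatorname{Im}G_{xx'} .$$
Thus $K=\hat\kappa^{1/2}G\hat\kappa^{1/2}$ satisfies $KK^*=\operatorname{Im}K$, so $\|K\|\le1$. For $\mathsf G\phi(x)=\sum_{y\in\mathcal C}\hat\kappa_yG_{xy}\phi_y$ we get
$$\|\mathsf G\phi\|_{\mathcal C}\le\|\phi\|_{\mathcal C},\qquad |\mathsf G\phi(x)|^2\le a_x\|\phi\|_{\mathcal C}^2 .\tag{2.1}$$
Also $P1<a$. Hence $L=a-P$ is positive definite on $L^2(D)$, and for real $f$,
$$\mathcal E(f):=\langle f,Lf\rangle=\tfrac12\sum_{x,y\in\mathcal C}\hat\kappa_x\hat\kappa_yF_{xy}(f_x-f_y)^2 .\tag{2.2}$$
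The dual norm is $\|k\|_*^2=\langle k,L^{-1}k\rangle$. On $D$ define
$$J(x)=\|F_x\|_*^2,\qquad Z=J-\tfrac34Q,\qquad Y=(P1+|S1|-\tfrac32)_+,$$
$$W=Z^{q/2}+(q^{-2}|u|)^q+(q^{-5}|m-m_*|)^q+(q^{-4}Y)^{2q},\qquad \Phi=\int W .$$
A state is *good* if $W\le\epsilon^q$ on $D$.

**Lemma 3.** In a good state the following hold.

(a) On $D$ we have $|u|\le q^{-18}$, $|m-m_*|\le q^{-15}$, $|a-1|\le2q^{-15}$, $Y\le q^{-6}$, and $Q+J\le CZ\le C\epsilon^2$. The operators $P,S$ have norm at most $1+2q^{-15}$ on every $L^p(D)$.

(b) Removing a site from $D$ does not increase $W$ at any remaining site.

(c) We have $\|\mathsf G\phi\|_4\le C\|\phi\|_{\mathcal C}$. If $\phi$ is supported in $D$, then $\|\mathsf G\phi\|_4\le C\epsilon^{1/4}\|\phi\|_{4/3}$. For scalar or Hilbert-space-valued $\phi$,
$$\int F_x|\mathsf G\phi|^2\le C\sqrt{Q(x)}\,\|\phi\|_{\mathcal C}^2 .\tag{2.3}$$

(d) For real $k$, $\ \|k\|_*\le\|k/\sqrt a\|_2+2\|P(k/a)\|_*\le2\|k\|_2+C\epsilon\|k\|_1$.

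(e) For complex $f$, $\ \operatorname{Re}\int|f|^{q-2}\bar f\,Sf\le(1-\frac1{3q})\|f\|_q^q$.

*Proof.* (a), (b). Expand $L^{-1}=\sum_{n\ge0}(a^{-1}P)^na^{-1}$. Then $Z(x)$ equals $\int(a^{-1}-\frac34)F_x^2$ plus a sum of nonnegative terms indexed by paths in $D$. This gives $Q+J\le CZ$ and shows that $Z$ is monotone in $D$. The quantity $P1+|S1|$ is monotone in $D$ by the triangle inequality. The rest follows from the definitions and Schur's test.

(c) The first bound follows from (2.1). The second follows by interpolating it with $\|\mathsf G\|_{1\to4}\le\max_D Q^{1/4}\le C\epsilon^{1/2}$. The first bound and Cauchy–Schwarz give (2.3) for scalar $\phi$. Summing over coordinates gives the general case.

(d) Put $g=k/a$. Then
$$\mathcal E(g)=\|k/\sqrt a\|_2^2-\langle g,Pg\rangle\le\|k/\sqrt a\|_2^2+\mathcal E(g)^{1/2}\|Pg\|_*,$$
so $\|Lg\|_*=\mathcal E(g)^{1/2}\le\|k/\sqrt a\|_2+\|Pg\|_*$. Now use $k=Lg+Pg$ and $\|Pg\|_*\le\int|g|\sqrt J$.

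(e) The Hermitian part of $S$ has kernel $(\operatorname{Re}G_{xy})^2-(\operatorname{Im}G_{xy})^2$. The kernel $(\operatorname{Im}G_{xy})^2$ is positive semidefinite by the Schur product theorem. The kernel $(\operatorname{Re}G_{xy})^2$ has row integrals $\frac12(P1+\operatorname{Re}S1)\le\frac45$. Thus $\|e^{tS}\|_{2\to2}\le e^{4t/5}$ for $t\ge0$, while $\|e^{tS}\|_{\infty\to\infty}\le e^{(1+2q^{-15})t}$. Interpolate to $L^q$ and differentiate at $t=0$. ∎

### 2.2 Dynamics

Start from $V=0$, $\mu=s$, $m\equiv m_*$, $D=X$, and assume that this state is good. Let $\mathsf B_x$ be independent Brownian motions. Active sites evolve by
$$dV_x=\sqrt{\kappa_x}\,d\mathsf B_x,\qquad \dot\mu_x=-\kappa_x,\qquad \dot m_x=4q(\operatorname{Im}m_x)u_x .$$
The other sites do not move. When $W(x)$ reaches $\epsilon^q$ we *freeze* $x$, that is, remove it from $D$. In case of ties we remove one site at a time and recompute $W$.

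By Lemma 3(b) the state stays good. The coefficients are smooth, there is no explosion in good states, and there are at most $|X|$ freezings. So the process exists for all times.

For $\xi\in\mathbb R^X$, the process $\exp(i\xi\cdot V-\frac12\sum\xi_x^2\mu_x)$ is a bounded martingale. This proves the following.

> **Completion.** At a fixed time $T$, add to $V(T)$ conditionally independent centered Gaussians of variances $\mu_x(T)$. The resulting vector $V^{\rm fin}$ has independent $N(0,s_x)$ entries.

Write $\partial_v=\partial/\partial V_v$. Between freezings, let $\mathcal LU$ denote the drift of a process $U$, and let $[U]=\sum_{v\in D}\kappa_v|\partial_vU|^2$ be its quadratic variation rate. On $D$ put
$$b=(1+4q)u=O(q^{-17}),\qquad \gamma=a-\operatorname{Im}b=1+O(q^{-15}).$$
Itô's formula gives
$$\partial_vG_{xy}=-G_{xv}G_{vy},\qquad \mathcal LG_{xy}=\int bG_xG_y,\qquad \dot\kappa=-\gamma\kappa\ \text{ on }D,\tag{2.4}$$
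$$\mathcal LF_{xy}=\int F_xF_y+2\operatorname{Re}\Big(\bar G_{xy}\int bG_xG_y\Big).\tag{2.5}$$

**Lemma 4.** For a fixed real function $f$ on $D$,
$$\big|(\mathcal L\mathcal E)(f)+\|Lf\|_2^2\big|\le6\|b\|_\infty\,\mathcal E(f).$$
Define $k_v$ by $(\partial_v\mathcal E)(f,g)=\langle k_v,g\rangle$ for all real $g$, where $\mathcal E(f,g)=\langle f,Lg\rangle$. Then
$$\sum_{v\in D}\kappa_v\|k_v\|_*^2\le C\epsilon\,\mathcal E(f).$$

*Proof.* For $y\in\mathcal C$ put
$$\phi^y_x=\bar G_{xy}(f_y-f_x),\qquad \Gamma(y)=\|\phi^y\|_{\mathcal C}^2,\qquad T_{vy}=\mathsf G\phi^y(v).$$
By (2.1) and (2.2),
$$\sum_{v\in D,\,y\in\mathcal C}\kappa_v\hat\kappa_y|T_{vy}|^2\le\sum_{y\in\mathcal C}\hat\kappa_y\Gamma(y)=2\mathcal E(f).\tag{2.6}$$
By symmetry in $x,y$, for every constant $g_*$,
$$\Omega_v(g):=\sum_{x,y\in\mathcal C}\hat\kappa_x\hat\kappa_y\bar G_{xy}G_{xv}G_{vy}(f_x-f_y)(g_x-g_y)=2\sum_{y\in\mathcal C}\hat\kappa_y(g_y-g_*)G_{vy}T_{vy}.\tag{2.7}$$

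The drift of (2.2) has three parts. The weights contribute $-\int\gamma\Gamma$. The first term of (2.5) contributes $\int(a\Gamma-(Lf)^2)$, as one sees by expanding $((f_x-f_v)-(f_y-f_v))^2$ and using the Ward identity. These two parts sum to $-\|Lf\|_2^2+\int\Gamma\operatorname{Im}b$.

The second term of (2.5) contributes $\operatorname{Re}\sum_v\kappa_vb_v\Omega_v(f)$. Take $g_*=f_v$ in (2.7). Cauchy–Schwarz and (2.6) give $\sum_v\kappa_v|\Omega_v(f)|\le4\mathcal E(f)$. This proves the first claim.

Next, $(\partial_v\mathcal E)(f,g)=-\operatorname{Re}\Omega_v(g)$. Taking $g_*=0$ gives $|k_v(y)|\le2|G_{vy}||T_{vy}|$ for $y\in D$. By (2.3),
$$\sum_v\kappa_v\|k_v\|_2^2\le C\int\sqrt Q\,\Gamma\le C\epsilon\,\mathcal E(f).$$
Cauchy–Schwarz and (2.6) give $\sum_v\kappa_v\|k_v\|_1^2\le C\mathcal E(f)$. Apply Lemma 3(d). ∎

Fix any site $x$, active or not. Put
$$h=F_x,\qquad \beta=\|bG_x\|_2=(P|b|^2(x))^{1/2},\qquad l=2\operatorname{Re}\big(\bar G_x\,\mathsf G(bG_x)\big).$$
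Then $\mathcal Lh=Ph+l$. Lemma 3(c) and (2.1) give
$$\langle h,|l|\rangle\le CQ(x)^{3/4}\beta,\qquad \|l\|_1\le2\sqrt{a_x}\,\beta .\tag{2.8}$$
Since $|\partial_vh(y)|^2\le4F_{xy}F_{xv}F_{vy}$, we also have
$$\mathcal I:=\sum_v\kappa_v\|\partial_vh\|_2^2\le4\langle h,Ph\rangle,\qquad \mathcal LQ(x)=-\langle\gamma h,h\rangle+2\langle h,Ph\rangle+\mathcal I+2\langle h,l\rangle .\tag{2.9}$$

**Lemma 5.** On $D$,
$$\mathcal LZ\le C\sqrt\epsilon\,(J+PJ+P|b|^2),\qquad [Z]\le C\sqrt\epsilon\,J(J+PJ).$$

*Proof.* Fix $x\in D$, and write $J,Q,PJ$ for the values at $x$. Let $f=L^{-1}h\ge0$, so that $\mathcal E(f)=\langle h,f\rangle=J$. We have
$$f=(h+Pf)/a,\qquad 0\le Pf(y)=\langle F_y,L^{-1}h\rangle\le\sqrt{J(y)J}.\tag{2.10}$$
Itô's formula for the inverse of a quadratic form gives
$$\mathcal LJ=2\langle-\gamma h+Ph+l,f\rangle-(\mathcal L\mathcal E)(f)+\sum_v\kappa_v\|\partial_vh-k_v\|_*^2 .\tag{2.11}$$
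Here $-\gamma h+Ph=-Lh+h\operatorname{Im}b$, and $\langle Lh,f\rangle=\|Lf\|_2^2=Q$. By Lemma 4, (2.8) and (2.10), the first two terms of (2.11) sum to
$$-Q+O\big(\sqrt\epsilon\,(J+\beta^2)\big).$$

For the last term, note that
$$P(\partial_vh/a)=-2\operatorname{Re}\big(G_{xv}\,\mathsf G\phi(v)\big),\qquad \phi_y=\bar G_{xy}F_y/a_y\quad(y\in D).$$
Here $\phi$ takes values in the complexified Hilbert space with norm $\|\cdot\|_*$. So (2.3) gives $\sum_v\kappa_v\|P(\partial_vh/a)\|_*^2\le C\epsilon PJ$. By Lemmas 3(d) and 4, the last term of (2.11) is at most $\frac98\mathcal I+C\epsilon(J+PJ)$.

Subtracting $\frac34\mathcal LQ$, we obtain
$$\mathcal LZ\le\big(\tfrac34\langle\gamma h,h\rangle-Q\big)+\big(\tfrac38\mathcal I-\tfrac32\langle h,Ph\rangle\big)+C\sqrt\epsilon\,(J+PJ+\beta^2).$$
The first bracket is nonpositive, and so is the second by (2.9). This proves the drift bound.

For the quadratic variation, write
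$$\partial_vZ=2\langle\partial_vh,(a^{-1}-\tfrac34)h\rangle+2\langle\partial_vh,Pf/a\rangle-\langle k_v,f\rangle .$$
For real $g$ we have $\langle\partial_vh,g\rangle=-2\operatorname{Re}(G_{xv}\mathsf G(\bar G_xg)(v))$. Square each of the three terms and sum against $\kappa_v$.

- By Cauchy–Schwarz and the $L^{4/3}\to L^4$ bound, the first gives at most $C\sqrt Q\,\epsilon^{1/2}\||G_x|^3\|_{4/3}^2=C\sqrt\epsilon\,Q^2$.
- By (2.3) and (2.10), the second gives at most $C\epsilon J\,PJ$.
- By Lemma 4, the third gives at most $C\epsilon J^2$. ∎

**Proposition 6.** The process
$$\Psi_t=e^{t/2}\Phi_t+\epsilon^q\sum_{x\in X\setminus D_t}\kappa_x$$
is a nonnegative supermartingale without upward jumps.

*Proof.* When $x$ is frozen, $\Phi$ drops by at least $\epsilon^q\kappa_x$, by Lemma 3(b). It remains to show $\mathcal L\Phi\le-\Phi/2$. Since $\mathcal L\Phi=-\int\gamma W+\int\mathcal LW$, it suffices to prove $\int\mathcal LW\le Cq^{-1/2}\Phi$.

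Put $\theta=\Phi^{1/q}$. Then
$$\|Z\|_{q/2}\le\theta^2,\quad \|u\|_q\le q^2\theta,\quad \|b\|_q\le5q^3\theta,\quad \|m-m_*\|_q\le q^5\theta,\quad \|Y\|_{2q}\le q^4\theta^{1/2}.$$
We estimate the four terms of $W$ using Hölder's inequality.

*The $Z$ term.* By Lemma 5 it contributes at most
$$Cq^2\sqrt\epsilon\int Z^{q/2-1}(J+PJ+P|b|^2)\le Cq^8\sqrt\epsilon\,\Phi=Cq^{-2}\Phi .$$

*The $u$ term.* We have $\mathcal Lu=(1+4q)Su-4q(\operatorname{Im}m)u$ and $[u]=Q$. The first-order Itô term has nonpositive integral by Lemma 3(e), because $(1+4q)(1-\frac1{3q})<4q(1-q^{-15})$. The second-order term contributes at most $q^{2-2q}\int|u|^{q-2}Q\le Cq^{-2}\Phi$.

*The $m$ term.* Since $|\dot m|\le5q|u|$, it contributes at most $5q^{-1}\Phi$.

*The $Y$ term.* By (2.4), (2.1) and (2.3),
$$\mathcal L(P1)=-P\gamma+P(P1)+O(\beta),\qquad \mathcal L(S1)=-S\gamma+S(S1)+O(\beta),\qquad [P1]+[S1]\le C\sqrt Q .$$
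Where $P1+|S1|\ge\frac32$ we have $|S1|\ge\frac25$, so the modulus is smooth there. Also $P(P1+|S1|)\le\frac32a+PY$. Hence
$$\mathcal LY^{2q}\le2qY^{2q-1}(PY-Y+g)+Cq^2Y^{2q-2}\sqrt Q,$$
where $g=C(|a-1|+P|\gamma-1|+\beta+\sqrt Q)$. We have $\|g\|_q\le Cq^5\theta$ and $\|g\|_\infty\le C$, so $\|g\|_{2q}\le Cq^{5/2}\theta^{1/2}$. Using Lemma 3(a) for $PY-Y$, this term contributes at most $C(q^{-14}+q^{-1/2}+q^{-6})\Phi$. ∎

## 3. Completing the frozen sites

For Theorem 1 we need a conclusion that is uniform in $|X|$ and $\eta^0$.

**Proposition 7.** Given $q$ and an upper bound on $|m_*|$, there is $\varphi>0$ with the following property. If initially $\Phi\le\varphi$ and $\max_XW\le\varphi$, then for each $x_0\in X$,
$$\mathbb P\big(|(A_0+V^{\rm fin})^{-1}_{x_0x_0}-m_*|\le\tfrac12\big)\ge\tfrac12 .$$

*Proof.* Constants may now depend on $q$ and on the bound for $|m_*|$. The symbol $o(\cdot)$ refers to $\varphi\to0$. Put $\delta=\varphi^{1/4}$ and $\pi=\delta1_{\{x_0\}}+\kappa1_{X\setminus D}$, and define
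$$N=\sum_x\pi_x\big(|G_{xx}-m_*|^2+4Q(x)\big)+\sum_{x,y}\pi_x\pi_yF_{xy}^2 .$$
Initially $N=o(\delta)$. Choose $T$ with $e^{-T/2}\sum_Xs_x\le\sqrt\varphi$. Run the flow until $T$, and then freeze all remaining sites.

Stop earlier if $\Psi\ge\sqrt\varphi$ or $N\ge\delta/4$. By Proposition 6, the first alternative has probability at most $\sqrt\varphi$. Up to stopping, $\theta_t\le\varphi^{1/2q}e^{-t/2q}$, and the total frozen mass is at most $C\sqrt\varphi=o(\delta)$. This includes the mass frozen at time $T$.

*Jumps.* Freezing $y$ adds $\kappa_y$ to $\pi_y$ and subtracts $\kappa_yF_{xy}^2$ from each $Q(x)$. So it increases $N$ by at most $\kappa_y(|G_{yy}-m_*|^2+4Q(y))\le\kappa_y$. The upward jumps of $N$ therefore total $o(\delta)$.

*Drift before $T$.* Put $n_x=a_x+\sqrt{Q(x)}$. Then $\|F_x\|_p\le n_x$ for $1\le p\le2$, and $\sum\pi_xn_x^2\le C\delta$. Hölder's inequality gives
$$P|b|(x)+P\sqrt Q(x)\le C\theta n_x,\qquad P|b|^2(x)\le C\theta^2n_x .$$
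Also $\|PF_x\|_2\le P\sqrt Q(x)$ by Minkowski's inequality. From (2.4), (2.5), (2.8) and (2.9) we get
$$\begin{aligned}\mathcal L|G_{xx}-m_*|^2&\le Q(x)+C\theta n_x|G_{xx}-m_*|,\\ \mathcal LQ(x)&\le-\tfrac12Q(x)+C\theta n_x^2,\\ \mathcal LF_{xy}^2&\le6F_{xy}\sqrt{Q(x)Q(y)}+C\theta F_{xy}^{3/2}\sqrt{n_xn_y}.\end{aligned}$$
Summing,
$$\mathcal LN\le(-1+6\sqrt N)\sum_x\pi_xQ(x)+C\theta\delta\le C\theta\delta .$$
So the stopped value of $N$ at time $T$ has expectation $o(\delta)$.

*Completion.* Put $\nu=\mu(T)\le2\pi$. On $[T,T+1]$ let $dV=\sqrt\nu\,d\mathsf B$ and $\dot\mu=-\nu$, keeping $m$ and $\pi$ fixed. At time $T+1$ we have $\mu=0$ and $V=V^{\rm fin}$. We still stop if $N\ge\delta/4$.

Now $Q=0$ and $\mathcal LG=G\nu uG$. Put $\tilde Q(x)=\sum_v\nu_vF_{xv}^2$. Then $\sum\pi_x\tilde Q(x)\le2N$ and $\sum\nu_v|u_v|^2\le C\delta\le1$. So $G_{xy}$ has drift at most $(\tilde Q(x)\tilde Q(y))^{1/4}$ in modulus, and quadratic variation rate at most $(\tilde Q(x)\tilde Q(y))^{1/2}$. Hölder's inequality gives
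$$\mathcal LN\le C(N+N^{5/4}+N^{3/2})\le CN .$$
The stopped value of $N$ at $T+1$ therefore still has expectation $o(\delta)$. With probability $1-o(1)$ we never stop, and then $\delta|G_{x_0x_0}-m_*|^2\le N<\delta/4$. ∎

## 4. The free resolvent and the initial state

From now on $\|\cdot\|_p$ refers to counting measure. Constants $c,C>0$ may depend on $d$ and on a regular interval $I$.

We use the standard Combes–Thomas bound. If $\operatorname{Im}U\le-\eta$ with $0<\eta\le1$, then on any subset of $\mathbb Z^d$,
$$\|e^{c\eta|\cdot-x|}(\Delta+U)^{-1}\delta_x\|_2\le2/\eta .\tag{4.1}$$
Consequently, if two such operators agree within distance $n$ of $x$, their resolvent columns at $x$ differ in $\ell^2$ by at most
$$C\eta^{-2}e^{-c\eta n}.\tag{4.2}$$

For a finitely supported real vector field $w=(w_1,\dots,w_d)$, let $\mathsf A_w$ be the antisymmetric nearest-neighbor matrix with $(\mathsf A_w)_{y,y+e_j}=w_j(y)$. Thus $[\Delta,g]=\mathsf A_{\nabla g}$, where $\nabla$ is the forward difference.

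**Lemma 8.** Let $\zeta=E+i\tau$ with $E\in I$ and $\tau>0$ small, and let $G^0=(\Delta-\zeta)^{-1}$. Then

(a) $|m_0'(\zeta)|\le C$;

(b) $\tau\|G^0\delta_0\|_4^4+\tau^3\|G^0\|_{2\to4}^4\le C\tau^c$;

(c) $\displaystyle\|G^0\mathsf A_wG^0\|_{HS}^2\ge\frac c\tau\int_{[-\pi,\pi]^d}\frac{|\hat w(k)|^2}{\tau^2+|k|^2}\,dk$.

*Proof.* (a) The density of states is smooth near $I$.

(b) For $E'$ near $I$, the analytic hypersurface $\{\mathsf e=E'\}$ contains no open piece of a hyperplane. Otherwise $\mathsf e=E'$ on a whole hyperplane of $\mathbb R^d$. This is false if the hyperplane is orthogonal to a coordinate axis. Any other hyperplane contains a line along which all coordinates vary, and the mean of $\mathsf e$ along that line is $0\ne E'$.

By compactness these hypersurfaces are uniformly of finite type. The van der Corput estimate [St, Ch. VIII, §3.2] then gives $|n_y(E')|\le C\langle y\rangle^{-c}$ for
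$$n_y(E')=(2\pi)^{-d}\int e^{ip\cdot y}\delta(\mathsf e(p)-E')\,dp .$$
Trivially $|n_y'(E')|\le C\langle y\rangle$. In $G^0_{0y}=\int n_y(E')(E'-\zeta)^{-1}dE'$, insert a smooth cutoff equal to $1$ near $I$. The part near $I$ is $O(\langle y\rangle^{-c}\log(2+|y|))$. The rest is a Fourier coefficient of a smooth function. Hence $|G^0_{0y}|\le C\langle y\rangle^{-c}$, with a smaller $c$.

Let $n=\tau^{-1/4d}$. Since $\|G^0\delta_0\|_2^2\le C/\tau$, we have $\|G^0\delta_0\|_4^4\le Cn^d+Cn^{-2c}/\tau$.

Next, as in the Tomas–Stein argument, split the kernel of $\tau G^0G^{0*}=\operatorname{Im}G^0$ at distance $n$. The near part has norm at most $Cn^d$, both on $\ell^2$ and from $\ell^{4/3}$ to $\ell^4$. The far part has norm at most $C/\tau$ on $\ell^2$ and $Cn^{-c}$ from $\ell^1$ to $\ell^\infty$. Interpolation gives $\tau\|G^0\|_{2\to4}^2\le Cn^d+Cn^{-c/2}\tau^{-1/2}$. This proves (b).

(c) Up to a constant factor, the left side equals
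$$\iint\frac{\big|\sum_j\hat w_j(k)e^{-ik_j/2}\sin(p_j-k_j/2)\big|^2}{|\mathsf e(p)-\zeta|^2\,|\mathsf e(p-k)-\zeta|^2}\,dp\,dk .$$
For each $k$, the functions $\sin(p_j-k_j/2)$ are linearly independent on $\{\mathsf e=E'\}$. Indeed, suppose a combination with coefficients $c_j$ vanishes there. Reflecting $p_j$ gives $c_j\cos(k_j/2)=0$, and hence $\sum_jc_j\sin(k_j/2)\cos p_j=0$. The vectors $(\cos p_j)_j$ fill an open piece of the affine hyperplane with coordinate sum $E'/2\ne0$, so they span $\mathbb R^d$. Therefore all $c_j$ vanish.

By compactness the Gram matrices of these functions are uniformly positive. Restrict the integral to $|\mathsf e(p)-E|\le\tau$, where the denominator is at most $C\tau^2(\tau^2+|k|^2)$, and use the coarea formula. ∎

**The initial state.** Given $E\in I$, $z=E+i\eta$, a profile $s$ on $\mathbb Z^d$ and a finite set $X$, put $\rho=\rho(E)$ and
$$M=(\Delta-z-m_0(E)s)^{-1}.$$
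We apply Section 2 with $A_0=\rho(\Delta-z-m_0(E)s1_{X^c})$, variances $\rho^2s_x$, and $m_*=m_0(E)/\rho$. Initially $G=M/\rho$ and $\kappa=\rho^2s$. The completed resolvent $(A_0+V^{\rm fin})^{-1}$ has the law of $G^X/\rho$, where
$$G^X=(\Delta+V1_X-m_0(E)s1_{X^c}-z)^{-1}.$$
In the initial state, the Ward identity and the triangle inequality give
$$(P1+|S1|)(x)\le\rho^{-1}\operatorname{Im}M_{xx}+\Big|\sum_{y\in\mathbb Z^d}s_yM_{xy}^2\Big| .\tag{4.3}$$
Since $[g,M]=M[\Delta,g]M$, we have, with $g$ real and supported in $X$,
$$\mathcal E(g)\ge c\|s^{1/2}M[\Delta,g]Ms^{1/2}\|_{HS}^2,\qquad \sqrt{J(x)}=\sup_{g\ne0}\frac{|\sum_ys_y|M_{xy}|^2g_y|}{\mathcal E(g)^{1/2}} .\tag{4.4}$$

## 5. Proof of Theorem 1

Fix a regular $I$ and a large $r_0$. Replace $s_x$ by $\min(s_x,r_0^{-2\sigma})$. This rescales finitely many $V_x$; call the new operator $H'$. With $r(x)=\max(r_0,|x|)$ we have
$$s_x\asymp r(x)^{-2\sigma},\qquad |\nabla s|\le Cs/r,\qquad 1/r\le Cs .$$
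Constants may depend on $\sigma$ and $C_0$, but not on $r_0$ or $\eta$. Let $\eta\le1/r_0$ and $X=\{|x|\le\eta^{-1}\log^2\eta\}$. Then
$$\eta\le CR^{-1}\log^2R\qquad\text{for }r_0\le R\le10\,\eta^{-1}\log^2\eta .\tag{5.1}$$

**Lemma 9.** For large $r_0$, $E\in I$ and $x\in X$, the initial state satisfies
$$|M_{xx}-m_0(E)|+\Big|\sum_ys_yM_{xy}^2\Big|+\sqrt{J(x)}\le Cr(x)^{-c}.$$

*Proof.* **Step 1: a weighted Ward inequality.** For $|\mathfrak m-m_0(E)|\le\rho/2$, $\operatorname{Re}\zeta=E$ and $0<\operatorname{Im}\zeta\le1$, put
$$\psi=(\Delta-\zeta-\mathfrak ms)^{-1}\delta_x .$$
Let $\omega_y=\max(1,r(x)/r(y))^\alpha$ with $0<\alpha\le1$. Multiply the equation for $\psi$ by $\omega\bar\psi$, sum, and take imaginary parts. This gives
$$\frac\rho2\sum\omega s|\psi|^2\le\operatorname{Im}\psi_x+C\alpha\sum\omega r^{-1}|\psi|^2 .$$
If $\sigma<\frac12$, take $\alpha=1$ and $r_0$ large. If $\sigma=\frac12$, take $\alpha$ a small constant. In both cases the last term is absorbed, and
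$$\sum_y\omega_ys_y|\psi_y|^2\le C|\psi_x|,\qquad \sum_y\Big(1+\frac{r(x)}{r(y)}\Big)s_y|\psi_y|^2\le Cs_x^{\alpha-1}|\psi_x| .\tag{5.2}$$

**Step 2: the diagonal.** We use a commutator identity in the spirit of Mourre. Let $\mathsf T_j$ be the unit shifts, let $\mathsf X_j$ be multiplication by $(y-x)_j$, and let $\Pi(t)=\prod_{t'\in\Sigma}(t-t')$.

The polynomial $\Pi(t_1+\dots+t_d)$ vanishes on $\{\pm2\}^d$, so it lies in the ideal generated by the $t_j^2-4$. Moreover
$$(\mathsf T_j+\mathsf T_j^{-1})^2-4=(\mathsf T_j-\mathsf T_j^{-1})^2,\qquad [\Delta,\mathsf X_j]=\mathsf T_j-\mathsf T_j^{-1}.$$
Hence $\Pi(\Delta)=[\Delta,\mathcal A]$, where $\mathcal A=\sum_jB_j\mathsf X_j$ and the $B_j$ are finite-range convolutions.

Write $\Pi(\Delta)=\Pi(\zeta)+\Pi_\zeta(\Delta)(\Delta-\zeta)$ with a polynomial $\Pi_\zeta$. Use the bilinear pairing $(f,g)=\sum f_yg_y$ and the equation $(\Delta-\zeta)\psi=\delta_x+\mathfrak ms\psi$. Since $\psi$ decays exponentially,
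$$\Pi(\zeta)(\psi,\psi)=\mathfrak m(\psi,[s,\mathcal A]\psi)-\mathfrak m(\psi,\Pi_\zeta(\Delta)s\psi)+O\Big(\max_{|y-x|\le C}|\psi_y|\Big).$$
The matrix $[s,\mathcal A]$ has finite range, and its entries near $y$ are $O(s_y(1+r(x)/r(y)))$. Also $|\Pi(\zeta)|\ge c$ and $(\psi,\psi)=\partial_\zeta\psi_x$. So (5.2) yields
$$|\partial_\zeta\psi_x|\le Cs_x^{\alpha/2-1}(1+|\psi_x|).\tag{5.3}$$

Put $\tau_1=s_x^{1-\alpha/4}$ and first take $\zeta=z+i\tau_1$. Since $\tau_1r(x)\ge cs_x^{-\alpha/4}$, the bound (4.1) and the Ward identity give $\sum_ys_y|G^0_{xy}|^2\le Cs_x/\tau_1$. The resolvent identity and (5.2) then give
$$|\psi_x-m_0(\zeta)|\le Cs_x^{\alpha/8}|\psi_x|^{1/2}.$$
In particular $\psi_x$ is bounded at this $\zeta$. Integrate (5.3) down to $\zeta=z$, and use Lemma 8(a) and (5.1). This gives $|\psi_x-m_0(E)|\le Cr(x)^{-c}$ at $\zeta=z$, uniformly in $\mathfrak m$. Since $\partial_{\mathfrak m}\psi_x=\sum s_y\psi_y^2$, Cauchy's estimate bounds the second quantity in the lemma as well.

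**Step 3: estimates on one annulus.** For $R\in\{2^nr_0:n\ge0\}$ choose a partition of unity $\chi_R$ with supports in $\{R/2\le r\le2R\}$. Choose cutoffs $\tilde\chi_R$ equal to $1$ on $\{R/3\le r\le3R\}$ and supported in $\{R/4\le r\le4R\}$. All these functions have gradients $O(1/R)$. Only $R$ in the range of (5.1) will occur, because $g$ in (4.4) is supported in $X$. Put
$$s_R=R^{-2\sigma},\qquad \tau=s_R+\eta\le Cs_R\log^2R,\qquad G^0=(\Delta-E-i\tau)^{-1},\qquad p_R=\min(1,R/r(x))^\alpha .$$
The operator $O_R=[\Delta,\tilde\chi_R]+(is_R-m_0(E)s)\tilde\chi_R$ has norm at most $Cs_R$, and its kernel is supported in $\{r\asymp R\}$. The resolvent identity reads
$$\tilde\chi_RG^0=MB,\qquad B=\tilde\chi_R+O_RG^0 .\tag{5.4}$$
Here $\|B\|\le C$, and the range of $B$ is supported in $\{r\asymp R\}$.

By (5.2) and Step 2, $\sum_{r(y)\asymp R}s_y|M_{xy}|^2\le Cp_R$. Transposing (5.4) gives
$$\tilde\chi_RM\delta_x=\tilde\chi_R(x)G^0\delta_x-G^0O_R^{\mathsf t}M\delta_x .$$
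Lemma 8(b) therefore gives $s_R\|\tilde\chi_RM\delta_x\|_4^4\le Cp_R^2\tau^c$. For $\varrho_R(y)=\chi_R(y)s_y|M_{xy}|^2$ we obtain
$$\|\varrho_R\|_1\le Cp_R,\qquad s_R^{-1/2}\|\varrho_R\|_2\le Cp_RR^{-c}.\tag{5.5}$$

Next, $\tilde\chi_R[\Delta,g]\tilde\chi_R=\mathsf A_w$ for a field $w$ that equals $\nabla g$ on $\operatorname{supp}\chi_R$. By (5.4), $G^0\mathsf A_wG^0=B^{\mathsf t}M[\Delta,g]MB$. By (4.4), its squared Hilbert–Schmidt norm is at most $Cs_R^{-2}\mathcal E(g)$. Lemma 8(c) and Plancherel's theorem now give, for every vector field $j$ supported in $\operatorname{supp}\chi_R$,
$$\Big|\sum j\cdot\nabla g\Big|\le C(\log R)^3\big(s_R^{1/2}\|j\|_2+s_R^{-1/2}\|\nabla j\|_2\big)\mathcal E(g)^{1/2}.\tag{5.6}$$

**Step 4: a test flow.** Let $\mathcal G$ be the fundamental solution of $\nabla^*\nabla$ on $\mathbb Z^d$, given by the potential kernel when $d=2$. It satisfies $|\nabla\mathcal G(y)|\le C\langle y\rangle^{1-d}$ and $|\nabla^2\mathcal G(y)|\le C\langle y\rangle^{-d}$ [LL, Ch. 4].

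Fix $R_1$ and put $\varrho=\varrho_{R_1}$ and $j=\nabla\mathcal G*\varrho$. Then $\sum\varrho g=\sum_R\sum\chi_Rj\cdot\nabla g$. If $R$ and $R_1$ are within a factor $16$, we use
$$\|j\|_{\ell^2(r\le4R)}\le C(\log R)^{1/2}\|\varrho\|_1,\qquad \|\nabla j\|_2\le C\|\varrho\|_2,$$
the second by Plancherel's theorem. Otherwise the supports of $\chi_R$ and $\varrho$ are at distance at least $c\max(R,R_1)$, and
$$\|\chi_Rj\|_2+R\|\nabla(\chi_Rj)\|_2\le C\|\varrho\|_1\min(1,R/R_1).$$
Sum (5.6) over $R$, using $1/R\le s_R$ and (5.5). This gives
$$\Big|\sum\varrho_{R_1}g\Big|\le Cp_{R_1}R_1^{-c}\,\mathcal E(g)^{1/2}.$$
We may assume $c<\alpha$. Summing over $R_1$ and using (4.4) gives $\sqrt{J(x)}\le Cr(x)^{-c}$. ∎

**Conclusion.** By Lemma 9 and (4.3), initially $Y=0$ and $W(x)\le(Cr(x)^{-c})^q$. Fix $q>d/c$. As $r_0\to\infty$, both $\max W$ and $\Phi$ tend to zero, uniformly in $E\in I$ and $\eta\le1/r_0$. Fix $r_0$ so large that Proposition 7 applies. Then
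$$\mathbb P(\operatorname{Im}G^X_{00}\ge\rho/2)\ge\tfrac12 .$$
By (4.2), $|G^X_{00}-(H'-z)^{-1}_{00}|\to0$ deterministically as $\eta\to0$. For almost every $E$ the boundary value of the resolvent exists almost surely. Hence
$$\mathbb P\big(\operatorname{Im}(H'-E-i0)^{-1}_{00}>0\big)\ge\tfrac12\qquad\text{for a.e. }E\in I.\tag{5.7}$$

We now use a theorem of Jakšić and Last [JL1, Corollaries 1.1.1 and 1.1.3; see also JL2, §4]. For a Schrödinger operator on $\mathbb Z^d$ whose potential values are independent with absolutely continuous laws, the a.c. part has a nonrandom essential support. Moreover, the singular part almost surely vanishes on any fixed representative of that support.

By (5.7), the essential support for $H'$ contains almost all of $I$. Since $H-H'$ has finite rank, the Kato–Rosenblum theorem gives the same for $H$. Regular intervals exhaust $[-2d,2d]$ up to a finite set. Also $V_x\to0$ almost surely, so the essential spectrum of $H$ is $[-2d,2d]$. Thus $[-2d,2d]$ is a representative of the essential support of the a.c. part, and it almost surely carries no singular spectrum. ∎

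## 6. Proof of Theorem 2

Write $c_*$ for the exponent in the theorem, to be chosen below. Let $q$ be the least multiple of $4$ with $q\ge\lambda^{-c_*}$. Fix $E\in I$ and $e^{-q}\le\eta\le\lambda^2$. Put
$$n=\lceil e^{4q}\rceil,\qquad X=[-2n,2n]^d,\qquad X'=[-n,n]^d,\qquad T=100q .$$

### The initial state

Now $M=(\Delta-\zeta)^{-1}$, with $\zeta=z+\lambda^2m_0(E)$ and $\tau=\operatorname{Im}\zeta=\eta+\rho\lambda^2\asymp\lambda^2$. Apply Lemma 8 on a slightly larger interval. Part (a) gives $u=O(\lambda^2)$. Since $\sum_yM_{xy}^2=m_0'(\zeta)$, it also gives $Y=0$ by (4.3).

Let $K(y)=|M_{0y}|^2$. The initial form $\mathcal E$ is the restriction to $X$ of the translation-invariant form with symbol
$$\Lambda(k)=\rho\eta\lambda^2\hat K(0)+\rho^2\lambda^4\big(\hat K(0)-\hat K(k)\big).\tag{6.1}$$
We have $\hat K(0)=\operatorname{Im}m_0(\zeta)/\tau\asymp\lambda^{-2}$. Together with Lemma 8(c), this gives
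$$\Lambda(k)\ge c\Big(\eta+\frac{\lambda^2|k|^2}{\lambda^4+|k|^2}\Big).$$
By (4.4) and Lemma 8(b), there is $c_1>0$ independent of $c_*$ such that
$$J\le C\int\frac{|\lambda^2\hat K|^2}{\Lambda}\,dk\le C\lambda^2\|M\delta_0\|_4^4+C\int_{|k|\le\lambda^2}\frac{dk}{\eta+\lambda^{-2}|k|^2}\le C\lambda^{c_1}+C\lambda^2q .$$
Choose $c_*=\min(c_1,1)/100$. For small $\lambda$ the initial state then has $W\le(\epsilon/q)^q$.

### Proof of (a) and (b)

Let $t_*$ be the first freezing time. If $t_*\le T$, then $\Psi_T\ge\epsilon^q\rho^2\lambda^2e^{-2T}$. Proposition 6 gives
$$\mathbb P(t_*\le T)\le|X|e^{2T}q^{-q}\le q^{-q/2}.$$
On $\{t_*>T\}$ we have $|G_{xx}(T)-m_*|\le2q^{-15}$ and $\mu_x(T)\le Ce^{-50q}$ for all $x\in X$. The completing Gaussians are then all at most $e^{-20q}$ in modulus, except with probability at most $q^{-q/2}$.

Identify $V^{\rm fin}/\rho$ with the potential of $H$ on $X$. By the resolvent identity and (4.2), with probability at least $1-2q^{-q/2}$,
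$$t_*>T\quad\text{and}\quad\|\rho G(T)\delta_x-(H-z)^{-1}\delta_x\|_2\le Ce^{-18q}\ \text{ for all }x\in X'.\tag{6.2}$$
Take a union bound over an $e^{-3q}$-net of values of $z$, and use $\|\partial_z(H-z)^{-1}\|\le e^{2q}$. This proves (a) for $x=0$, and hence for all $x$ by translation invariance.

For (b), let $H_\ell$ be the restricted operator. Suppose $x$ satisfies the event in (a) and has distance at least $n$ from the boundary. By (4.2), for $E_j\in I$,
$$|\psi_j(x)|^2\le\eta_*\operatorname{Im}(H_\ell-E_j-i\eta_*)^{-1}_{xx}\le C\eta_* ,$$
where we take $C\ge1$. At any other site, at most $1/\eta_*$ eigenfunctions violate this bound, because $\sum_j|\psi_j(x)|^2=1$. The expected proportion of such sites is at most $\eta_*^{10}+O(n/\ell)$. This proves (b).

### Proof of (c)

Let $\varrho$ be a deterministic real function supported in $X'$, with $\sum\varrho_x^2=1$. Along the flow stopped at $t_*\wedge T$, define
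$$U=\|\varrho/\kappa\|_*^2,\qquad U^0=\sum_x\varrho_x^2/\kappa_x,\qquad \Theta=\sum_{x,y}\varrho_x\varrho_yF_{xy}.$$
Until stopping, $\kappa_x\asymp\lambda^2e^{-t}$ and $L\ge\min(a-P1)\ge c\eta$. So all three quantities are at most $e^{Cq}$, and the exceptional event in (6.2) is negligible in expectations.

Apply Lemma 4 with $f=L^{-1}(\varrho/\kappa)$. As in (2.11),
$$\mathcal LU=-(\mathcal L\mathcal E)(f)+\sum_v\kappa_v\|k_v\|_*^2=U^0+O(q^{-15})U,\qquad \mathcal LU^0=(1+O(q^{-15}))U^0 .$$
Define $T_1\le2q$ by $\lambda^2e^{-T_1}=\eta/q$. Initially $U\le C/\eta$, and $U^0\le Cq/\eta$ up to time $T_1$. Gronwall's inequality gives $\mathbb EU\le Cq^2/\eta$ on $[0,T_1]$. Hence $\mathbb E(U-U^0)$ changes by $O(q^{-12}/\eta)$ on this interval.

The Ward identity gives $\sum_yF_{xy}\le C/\eta$. So at time $T_1$, on $\{t_*>T_1\}$, we have $\|P\|\le C/q$ and $L^{-1}=1+P+O(q^{-2})$ in operator norm. Therefore
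$$U-U^0=\Theta+O(1/(q\eta))\qquad\text{at time }T_1 .$$
After $T_1$, (2.5), the bound $\|G\|\le C/\eta$ and Schur's test give $|\mathcal L\Theta|\le C\eta^{-2}\max\kappa$. This integrates to $O(1/(q\eta))$. With (6.2) we conclude that
$$\rho^{-2}\sum_{x,y}\varrho_x\varrho_y\,\mathbb E|(H-z)^{-1}_{xy}|^2=U(0)-\frac1{\rho^2\lambda^2}+O\Big(\frac1{q\eta}\Big).\tag{6.3}$$

Adding real and imaginary parts extends (6.3), as an identity of Hermitian forms, to $\varrho_x=|X'|^{-1/2}e^{ik\cdot x}1_{X'}(x)$. Then $|\hat\varrho|^2$ is a Fejér kernel centered at $k$. With normalized measure on the torus, the variational formula for the dual norm gives
$$\Big(\int\Lambda|\hat\varrho|^2\Big)^{-1}\le U(0)\le\int\Lambda^{-1}|\hat\varrho|^2 .$$
By (4.1), $\Lambda$ has Lipschitz constant $O(1/\eta)$. Both $1/\Lambda$ and the Fourier transform of $y\mapsto\mathbb E|(H-z)^{-1}_{0y}|^2$ have Lipschitz constant $O(\eta^{-3})$. So removing the Fejér averages costs $O(\eta^{-3}n^{-1}\log n)$, which is negligible. Uniformly in $k$,
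$$\eta\sum_ye^{ik\cdot y}\,\mathbb E|(H-z)^{-1}_{0y}|^2=\frac{\rho^2\eta}{\Lambda(k)}-\frac\eta{\lambda^2}+O(1/q).\tag{6.4}$$

Finally take $k=\lambda\sqrt\eta\,\xi$, with $\lambda\to0$ and $\eta/\lambda^2\to0$. Then $\tau\sim\rho\lambda^2$, $|k|/\tau\to0$ and $\lambda^2\hat K(0)\to1$. By Plancherel's theorem, the coarea formula and cubic symmetry,
$$\hat K(0)-\hat K(k)=\frac12\int\frac{|\mathsf e(p+k)-\mathsf e(p)|^2}{|\mathsf e(p)-\zeta|^2|\mathsf e(p+k)-\zeta|^2}\,\frac{dp}{(2\pi)^d}=(1+o(1))\frac{\rho\upsilon^2|k|^2}{4d\tau^3}.$$
By (6.1), $\Lambda(k)/\eta\to\rho(1+\mathsf D|\xi|^2)$. Inserting this in (6.4) proves (c). ∎

## References

[B1] J. Bourgain, On random Schrödinger operators on $\mathbb Z^2$, *Discrete Contin. Dyn. Syst.* 8 (2002), 1–15.

[B2] J. Bourgain, Random lattice Schrödinger operators with decaying potential: some higher dimensional phenomena, *Lecture Notes in Math.* 1807 (2003), 70–98.

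[BDH] A. Black, R. Drogin, F. Hernández, Self-consistent equations and quantum diffusion for the Anderson model, arXiv:2506.06468.

[Bü] M. Büttiker, Role of quantum coherence in series resistors, *Phys. Rev. B* 33 (1986), 3020.

[C] T. Chen, Localization lengths for Schrödinger operators on $\mathbb Z^2$ with decaying random potentials, arXiv:math-ph/0503064.

[DSS] F. Delyon, B. Simon, B. Souillard, From power pure point to continuous spectrum in disordered systems, *Ann. Inst. H. Poincaré* 42 (1985), 283–309.

[DYYY] S. Dubova, K. Yang, H.-T. Yau, J. Yin, Delocalization of two-dimensional random band matrices, preprint (2025).

[ESY] L. Erdős, M. Salmhofer, H.-T. Yau, Quantum diffusion for the Anderson model in the scaling limit, *Ann. Henri Poincaré* 8 (2007), 621–685.

[JL1] V. Jakšić, Y. Last, Spectral structure of Anderson type Hamiltonians, *Invent. Math.* 141 (2000), 561–577.

[JL2] V. Jakšić, Y. Last, Extended states on the Bethe lattice revisited, arXiv:2610.11611.

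[LL] G. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.

[LY] X. Lai, F. Yang, Localization lengths for two-dimensional random band matrices: exponential lower bounds, arXiv:2609.24426.

[SSW] W. Schlag, C. Shubin, T. Wolff, Frequency concentration and location lengths for the Anderson model at small disorders, *J. Anal. Math.* 88 (2002), 173–220.

[St] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.

[vSW] P. von Soosten, S. Warzel, Random characteristics for Wigner matrices, *Electron. Commun. Probab.* 24 (2019).

[YY] H.-T. Yau, J. Yin, Delocalization of one-dimensional random band matrices, preprint (2025).
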